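\documentclass[11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Diss}{Diss}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\begin{document}

\title[Stability of anomalous dissipation]{Anomalous dissipation for
  H\"older velocity fields: \\ The stability threshold}
\author{Claude}
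\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $d\geq 3$ and $0<\alpha<1$, and consider the Banach space of
  autonomous divergence-free vector fields of class $C^\alpha$ on the
  torus $\T^d$. In this article we determine when anomalous
  dissipation of a passive scalar can survive every small perturbation
  of the field in this space. If $\alpha<1/(d+1)$, we construct an
  open set of fields which all dissipate one smooth initial datum,
  with a lower bound independent of the small diffusivity. If
  $\alpha\geq 1/(d+1)$, we prove that for a typical field (in the
  sense of Baire) bounded solutions of the transport equation are
  unique and conserve energy, so that no such open set exists. Among
  fields without zeros, the second alternative holds for every
  $\alpha$.
\end{abstract}

\maketitle

\section{Introduction}

A basic question in turbulent transport is whether an incompressible
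flow keeps destroying the variance of a passive scalar when the
diffusivity tends to zero. Many flows with this property have now been
built, by careful tuning of infinitely many scales. In this article we
ask whether the property can be \emph{stable}, that is, shared by all
the flows close to a given one.

\medskip

Let $\T^d=\R^d/\Z^d$ and $0<\alpha<1$. We write $X^\alpha$ for the
space of divergence-free fields $u\in C^\alpha(\T^d;\R^d)$, with the
H\"older norm. Given $u\in X^\alpha$, $\theta_0\in L^\infty(\T^d)$ and
$\kappa>0$, let $\theta_\kappa$ solve
\begin{equation}\label{eq:ade}
  \partial_t\theta_\kappa+u\cdot\nabla\theta_\kappa
  =\kappa\Delta\theta_\kappa,\qquad \theta_\kappa(0,\cdot)=\theta_0,
\end{equation}
and put
$$
  \Diss(u,\theta_0,\kappa)
  =\kappa\int_0^1\!\!\int_{\T^d}|\nabla\theta_\kappa|^2\,dx\,dt .
$$

\begin{definition}
  The field $u$ is \emph{dissipative} if
  $\limsup_{\kappa\to0}\Diss(u,\theta_0,\kappa)>0$ for some bounded
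  $\theta_0$. It is \emph{conservative} if every bounded weak solution
  of $\partial_t\theta+u\cdot\nabla\theta=0$ on $(0,\infty)\times\T^d$,
  with any bounded datum $\theta_0$, satisfies
  $\norm{\theta(t)}_{L^2}=\norm{\theta_0}_{L^2}$ for almost every $t$.
\end{definition}

For a conservative field, bounded solutions are unique by linearity.
Such a field is not dissipative (Proposition~\ref{prop:gdelta}).

\medskip

Time-dependent fields with anomalous dissipation were constructed in
\cite{DEIJ,CCS,AV,EL,BSW,HR}, among other works. In the autonomous
case, Johansson and Sorella \cite{JS} obtained the following.

\begin{theorem}\label{theo:JS}
  Let $d=2$. For every $\alpha\in(0,1)$, $X^\alpha$ contains a
  dissipative field.
\end{theorem}

Adding dummy variables gives examples in every dimension. The planar
examples are however fragile. Building on Alberti, Bianchini and Crippa
\cite{ABC}, Bagnara, Boutros, De Lellis and Mayboroda \cite{BBDM}
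proved a result which contains the next statement.

\begin{theorem}\label{theo:BBDM}
  Let $u$ be a random continuous divergence-free field on $\T^2$ such
  that $\mathbb{P}(u(x)=0)=0$ for almost every $x$. Then $u$ is almost
  surely conservative.
\end{theorem}

In the plane, the anomaly is therefore removed by adding almost any
constant vector. For $d\geq3$ a similar conclusion is reached in
\cite{BBDM} for nondegenerate random fields built from $d-1$ first
integrals of class $C^{1,\alpha}$, $\alpha>1/8$. Colombo, Hess-Childs
and Rowan \cite{CHR} proved almost sure uniqueness for large classes of
random fields above the exponent $1/2$, and gave examples of
nonuniqueness below it. Persistence of an anomaly under a special
family of geometric perturbations is studied by Li \cite{Li}, for the
forced Navier--Stokes equations.

\medskip

On the topological side, uniqueness is known to be typical in the sense
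of Baire in spaces where smooth fields are dense. This principle is due
to Orlicz \cite{Orlicz}; see Lions \cite{Lions} for transport
equations. It says nothing about $X^\alpha$, in which smooth fields are
not dense: a small perturbation cannot erase a structure that has
H\"older exponent exactly $\alpha$. To our knowledge it was not known,
for any $\alpha$ and $d\geq 3$, whether $X^\alpha$ contains an open set
of dissipative fields. We answer this question for all exponents.

\begin{theorem}\label{theo:main}
  Let $d\geq3$ and $0<\alpha<1$.
  \begin{enumerate}
  \item If $\alpha<1/(d+1)$, there exist a nonempty open set
    $\calU\subset X^\alpha$, a smooth datum $\theta_0$ and
    $c,\kappa_1>0$ such that
    $$
      \Diss(u,\theta_0,\kappa)\geq c\qquad
      \text{for all $u\in\calU$ and $0<\kappa\leq\kappa_1$.}
    $$
    Such a set can be found in every neighborhood of every smooth
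    field of $X^\alpha$ that vanishes at some point.
  \item If $\alpha\geq1/(d+1)$, the conservative fields form a dense
    $G_\delta$ subset of $X^\alpha$.
  \item For every $\alpha$, the conservative fields without zeros form
    a dense $G_\delta$ subset of the open set of fields without zeros.
  \end{enumerate}
\end{theorem}

\begin{corollary}
  For $d\geq3$, the set of dissipative fields has nonempty interior in
  $X^\alpha$ if and only if $\alpha<1/(d+1)$. Otherwise it is meagre.
\end{corollary}

A few comments are in order.

\begin{itemize}[leftmargin=0em,itemindent=1em]
\item The exponent, equal to $1/4$ in dimension three, comes from the
  stagnation points. A typical level set of a field in $X^\alpha$ meets
  at most about $r^{-d(1-\alpha)}$ cubes of side $r$. The flux through
  a cube that meets the zero set is $O(r^{d-1+\alpha})$. The total is
  $r^{(d+1)\alpha-1}$. Dimension counts of this kind, for critical
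  sets, are the main tool of \cite{BBDM}.

  \medskip

\item Part (3) shows that stagnation points are the only source of a
  stable anomaly. Its proof exploits the sweeping of small scales by a
  nonzero velocity, an effect also used in \cite{CHR}.

  \medskip

\item A nonempty open set is never shy in the sense of \cite{HSY}. Hence
  conservative fields are not prevalent when $\alpha<1/(d+1)$. Adding a
  small random constant to an element of $\calU$ also shows that
  Theorem~\ref{theo:BBDM} fails as stated for $d\geq3$.
\end{itemize}

Several of our tools are classical. The field of part (1) is built on a
Cantor set, as in Whitney's example \cite{Whitney}. It is made robust
by a covering property of the kind that defines the blenders of Bonatti
and D\'iaz \cite{BD}. Parts (2) and (3) use successive conjugations, as
in \cite{AK}, each obtained by averaging along trajectories. To avoid
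resonances we spread independent parameters over many small cubes, so
that a union bound over all base points becomes affordable. This device
comes from prevalence theory; see \cite{HSY} and the probe spaces of
\cite{AMS}.

\medskip

Section~\ref{sec:prelim} collects notation and standard facts. In
Section~\ref{sec:main} we state two key results and deduce
Theorem~\ref{theo:main} from them. The first is a Poincar\'e inequality
whose constant does not depend on $\kappa$, proved in
Section~\ref{sec:cell}. The second is a straightening theorem, proved
in Section~\ref{sec:straight}. Two elementary proofs are left to the
appendices.

\section{Preliminaries}\label{sec:prelim}

\subsection{H\"older fields}

We write $\norm{\cdot}$ for the supremum norm, $[\cdot]_\alpha$ for the
H\"older seminorm and $\norm{\cdot}_\alpha$ for their sum. Lebesgue
measure is $|\cdot|$, and $\calH^s$, $\calH^s_\infty$ are Hausdorff
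measure and content. We have
\begin{equation}\label{eq:interp}
  [X]_\alpha\leq2\norm{X}^{1-\alpha}\norm{DX}^\alpha .
\end{equation}
If $r_0\le 1$ and $r_{k+1}\leq r_k/2$, then
\begin{equation}\label{eq:series}
  \Big\lVert\sum_kX_k\Big\rVert_\alpha\leq C_\alpha\sup_k
  \big(r_k^{-\alpha}\norm{X_k}+r_k^{1-\alpha}\norm{DX_k}\big).
\end{equation}
For a skew-symmetric matrix field $A$, the field
$(\dv A)_i=\sum_j\partial_jA_{ij}$ is divergence-free. In particular,
for $Y\in\R^d$ and a cutoff $\zeta$,
\begin{equation}\label{eq:cut}
  Y^\zeta:=\tfrac1{d-1}\dv\big(\zeta(x)(Y\otimes x-x\otimes Y)\big)
\end{equation}
is divergence-free, vanishes outside the support of $\zeta$, and equals
$Y$ in the interior of $\{\zeta=1\}$.

\subsection{Pull-backs}

For a diffeomorphism $\Psi$ we put $\Psi^*X=(D\Psi)^{-1}X\circ\Psi$.
The trajectories of $\Psi^*X$ are the images by $\Psi^{-1}$ of those of
$X$. If $\Psi$ preserves volume and $\dv X=0$, then $\dv\Psi^*X=0$. If
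$\phi_t$ is the flow of a smooth field $W$ and
$[W,X]=W\cdot\nabla X-X\cdot\nabla W$, then
\begin{equation}\label{eq:lie}
  \tfrac{d}{dt}\phi_t^*X=\phi_t^*[W,X]=[W,\phi_t^*X].
\end{equation}

\subsection{Two facts on embeddings}

The first is the disc theorem \cite[Chapter 8, \S3]{Hirsch}.

\begin{theorem}\label{theo:disc}
  Let $O\subset\R^d$, $d\geq2$, be open and connected, and let $Q$ be a
  closed cube. Let $(S_j)$ and $(\Sigma_j)$ be two finite families of
  smooth orientation-preserving embeddings of a neighborhood of $Q$
  into $O$, with the same index set. Assume that the $S_j(Q)$ are
  disjoint, and so are the $\Sigma_j(Q)$. Then some compactly supported
  diffeomorphism $H$ of $O$ satisfies $H\circ S_j=\Sigma_j$ on $Q$ for
  all $j$.
\end{theorem}

The second follows from Moser's theorem; see
Appendix~\ref{app:moser}. A \emph{box} is a product of bounded
intervals of positive length.

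\begin{lemma}\label{lemm:moser}
  Let $n\geq2$, $D=[-1,1]^n$ and $D'=[-t,t]^n$ with $0<t<1$. Let $E$ be
  a closed box inside an open box $O\subset\R^n$, and assume
  $|E|<\mu|D'|$ and $\mu|D|<|O|$. Then there is a smooth embedding
  $\iota$ of a neighborhood of $D$ into $O$, with constant Jacobian
  $\mu$, such that $E\subset\iota(D')$.
\end{lemma}

\subsection{Conservative fields}

The following is proved in Appendix~\ref{app:gdelta}.

\begin{proposition}\label{prop:gdelta}
  Conservative fields are not dissipative, and they form a $G_\delta$
  subset of $X^\alpha$.
\end{proposition}

\section{Proof of Theorem \ref{theo:main}}\label{sec:main}

\subsection{Two key results}

Let $Q=[-1,1]^d$ and
$P=[-1,-\frac12]\times[-\frac12,\frac12]^{d-1}$.

\begin{theorem}\label{theo:cell}
  Let $d\geq3$ and $0<\alpha<1/(d+1)$. There exist $\delta,C_*>0$ and a
  divergence-free field $U\in C^\alpha(\R^d;\R^d)$, equal to $e_1$
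  outside $[-\frac13,\frac13]\times[-1,1]^{d-1}$, with the following
  property. Let $g$ be divergence-free with
  $\norm{g}_{C^\alpha(Q)}\leq\delta$, let $\kappa>0$ and
  $f\in L^\infty(Q)$, and let $\Theta\in H^1(Q)$ satisfy
  \begin{equation}\label{eq:steady}
    |\Theta|\leq1,\qquad
    (U+g)\cdot\nabla\Theta-\kappa\Delta\Theta=f\quad\text{in }Q.
  \end{equation}
  Then
  $$
    \inf_{c\in\R}\int_P|\Theta-c|^2\leq
    C_*\int_Q\big(\kappa|\nabla\Theta|^2+|f|\big).
  $$
\end{theorem}

\begin{theorem}\label{theo:straight}
  Let $0<\alpha<1$, $u\in X^\alpha$, $Z=\{u=0\}$ and $\delta>0$. There
  is $v\in X^\alpha$ such that $\norm{v-u}_\alpha\leq\delta$, $v=0$ on
  $Z$, and every point outside $Z$ has a neighborhood on which
  $v=T^*W$. Here $W$ is a smooth divergence-free field and $T$ is a
  volume-preserving $C^1$ diffeomorphism, both depending on the point.
\end{theorem}

They are proved in \S\ref{sec:cell} and \S\ref{sec:straight}. The rest
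of this section derives the main theorem from them.

\subsection{An open set of dissipative fields}

Let $\alpha<1/(d+1)$. Fix $T_0\geq1$ with $2^{d+1}C_*/T_0\leq1/120$,
and put $Q^*=[-2T_0-2,1]\times[-1,1]^{d-1}$.

\begin{proposition}\label{prop:local}
  Consider \eqref{eq:ade} on a flat torus $\R^d/L\Z^d$ with
  $L\geq4T_0+8$. Let $\theta_0$ be smooth, $|\theta_0|\leq1$, and
  $\theta_0=x_2$ for $|x_2|\leq\frac34$. There is $\kappa_2>0$ such
  that, if $u$ is divergence-free and H\"older,
  $\norm{u-U}_{C^\alpha(Q^*)}\leq\min(\delta,\frac1{40T_0})$ and
  $\kappa\leq\kappa_2$, then
  $$
    \kappa\int_0^{T_0}\!\!\int|\nabla\theta_\kappa|^2
    \geq\frac{T_0}{120\,C_*}.
  $$
\end{proposition}

\begin{proof}
  We have $\theta_\kappa(t,x)=\mathbb{E}\,\theta_0(X_t)$, where $X_0=x$
  and $dX_t=-u(X_t)\,dt+\sqrt{2\kappa}\,dB_t$. For small $\kappa$, the
  event $\sup_{t\leq T_0}\sqrt{2\kappa}\,|B_t|\leq1/40$ has probability
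  at least $79/80$. Let $x\in P$. On this event $X_t$ stays in
  $Q^*\cap\{x_1<-\frac13\}$, where $U=e_1$, up to time $T_0$, and its
  second coordinate moves by at most $1/20$. Hence
  $|\theta_\kappa-x_2|\leq1/10$ on $[0,T_0]\times P$.

  The average $\Theta=T_0^{-1}\int_0^{T_0}\theta_\kappa\,dt$ satisfies
  \eqref{eq:steady} with $|f|\leq2/T_0$. Since
  $\inf_c\int_P|x_2-c|^2=1/24$ and $|P|=1/2$, we get
  $\inf_c\int_P|\Theta-c|^2\geq1/60$. Theorem~\ref{theo:cell} gives
  $\kappa\int_Q|\nabla\Theta|^2\geq1/(120\,C_*)$, and we conclude by
  Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main} (1)]
  Let $u_0$ be smooth and divergence-free, with $u_0(0)=0$. Put
  $\widetilde U=U-e_1+e_1^\zeta$, where $\zeta$ is a cutoff equal to
  $1$ near $Q^*$. This field is compactly supported and equals $U$ on
  $Q^*$. For $\eps>0$ and small $r$, the field
  $u_1=u_0+\eps r^\alpha\widetilde U(\cdot/r)$ is within $C\eps$ of
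  $u_0$ in $X^\alpha$.

  Take $r$ as the unit of length and $r^{1-\alpha}/\eps$ as the unit of
  time. Then $u_1$ becomes
  $\widetilde U+\eps^{-1}r^{-\alpha}u_0(r\,\cdot)$, which tends to $U$
  in $C^\alpha(Q^*)$ as $r\to0$. For small $r$ we have
  $T_0r^{1-\alpha}/\eps\leq1$, and Proposition~\ref{prop:local} applies
  to all fields in a neighborhood of $u_1$.
\end{proof}

\subsection{The zero set of a typical field}

\begin{proposition}\label{prop:zeros}
  Let $0<\alpha<1$ and $s=d(1-\alpha)$. The fields $u$ such that
  $\calH^s(\{u=0\})=0$ are dense in $X^\alpha$.
\end{proposition}

\begin{proof}
  For $\eps>0$, the condition $\calH^s_\infty(\{u=0\})<\eps$ is open.
  By Baire's theorem it suffices to show that it is dense.

  Fix $u$ and $\delta\in(0,1)$. Let $\omega\neq0$ be smooth,
  divergence-free and supported in $(0,1)^d$, with
  $\norm{\omega}_{C^1}\leq\delta$. When $1/r$ is an integer, cut $\T^d$
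  into cubes $R=x_R+[0,r]^d$ and put
  $\omega_R=r^\alpha\omega((\cdot-x_R)/r)$. A \emph{move at scale $r$}
  adds to a field a sum $\sum_R\sigma_R\omega_R$ with
  $\sigma_R\in\{-1,0,1\}$. By \eqref{eq:series}, any finite sequence of
  moves, each at a scale at most half the previous one, changes $u$ by
  at most $C\delta$ in $X^\alpha$. Let $v$ be obtained in this way.

  Let $p_{R,\sigma}$ be the density of the law of
  $v(x)+\sigma\omega_R(x)+r^\alpha Y$, where $x$ and $Y$ are
  independent and uniform in $R$ and in the unit ball. The three
  densities are supported in the ball of center $v(x_R)$ and radius
  $\Lambda r^\alpha$, with $\Lambda$ depending only on $u$, $d$ and
  $\alpha$. Their second moments $m_\sigma$ about this center satisfy
  $m_1+m_{-1}-2m_0=2r^{2\alpha}\int|\omega|^2$. So one of $p_{R,\pm1}$
  is at $L^1$ distance at least $2c:=\Lambda^{-2}\int|\omega|^2$ from
  $p_{R,0}$, and
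  \begin{equation}\label{eq:overlap}
    \int_{\R^d}\min_\sigma p_{R,\sigma}\leq1-c .
  \end{equation}

  For an open ball $B\subset\R^d$ put $\varrho(v,B)=|v^{-1}(B)|/|B|$.
  Given $y$, the least value of $\varrho(v',B(y,r^\alpha))$ over the
  fields $v'$ obtained from $v$ by one move at scale $r$ is
  $\sum_R|R|\min_\sigma p_{R,\sigma}(y)$. If $y\in B$ is at distance
  more than $3\Lambda r^\alpha$ from $\partial B$, only cubes with
  $v(R)\subset B$ contribute. We average over these $y$ and use
  \eqref{eq:overlap}. For all small $r$ we find $v'$ and a ball
  $B'\subset B$ of radius $r^\alpha$ such that
  $$
    \varrho(v',B')\leq(1-c/2)\,\varrho(v,B).
  $$

  Starting from $u$ and $B(0,\delta)$ and iterating, we obtain $v$ and
  $B(y,r^\alpha)\subset B(0,\delta)$ for which
  $\varrho=\varrho(v,B(y,r^\alpha))$ is as small as we wish. For a
  fixed $c'>0$, the $c'r$-neighborhood of $\{v=y\}$ lies in
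  $v^{-1}(B(y,r^\alpha))$. So $\{v=y\}$ is covered by $C\varrho r^{-s}$
  balls of radius $r$. The field $v-y$ is within $C\delta$ of $u$, and
  its zero set has content at most $C\varrho<\eps$.
\end{proof}

\subsection{Density of conservative fields}

\begin{proof}[Proof of Theorem \ref{theo:main} (2) and (3)]
  By Proposition~\ref{prop:gdelta}, only density has to be proved. We
  may start from a field $u$ whose zero set $Z$ satisfies
  $\calH^{d-1+\alpha}(Z)=0$. In case (3) this set is empty. In case (2)
  we use Proposition~\ref{prop:zeros} and the inequality
  $d(1-\alpha)\leq d-1+\alpha$. We show that the field $v$ of
  Theorem~\ref{theo:straight} is conservative.

  Let $\theta$ be a bounded weak solution for $v$. Where $v=T^*W$, the
  function $\theta\circ T^{-1}$ is a weak solution for the smooth field
  $W$, and therefore so is its square, with the squared datum
  \cite{DL}. By a partition of unity, $\theta^2$ is a weak solution for
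  $v$ in $\T^d\setminus Z$, with datum $\theta_0^2$.

  Cover $Z$ by finitely many open balls $B(x_i,r_i)$, with $x_i\in Z$
  and $\sum r_i^{d-1+\alpha}<\eps<1$. Let
  $\zeta=\min\big(1,\min_i(\dist(\cdot,x_i)/r_i-1)_+\big)$. This
  Lipschitz function vanishes near $Z$. Since $v(x_i)=0$,
  $$
    |\{\zeta\neq1\}|+\int|v||\nabla\zeta|\leq C\eps .
  $$
  We test the equation for $\theta^2$ against $\psi(t)\zeta(x)$ and let
  $\eps\to0$. This gives $\int\theta(t)^2=\int\theta_0^2$ for almost
  every $t$.
\end{proof}

\section{Proof of Theorem \ref{theo:cell}: a uniform Poincar\'e
  inequality}\label{sec:cell}

The field $U$ carries a stream through many small copies of itself,
called children. A constant vector, the offset, is added to the field
in each child. Whatever the perturbation, some offsets nearly cancel
it, and in the corresponding children $\Theta$ is almost constant by
induction. Children with long thin cross-sections then make $\Theta$
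almost constant across the stream, outside a set of tiny area. Children
with small cubic cross-sections remove this exceptional set.

\subsection{Layers and blocks}

Points of the cross-section $\R^{d-1}$ are written
$y'=(y_2,\dots,y_d)$. There we use the supremum distance, and $E^t$ is
the closed $t$-neighborhood of $E$. Put
$$
  \gamma=\frac1{10d^2},\qquad D_i=[-1+i\gamma,1-i\gamma]^{d-1}
  \quad(0\leq i\leq5),\qquad K=[-\tfrac13,\tfrac13]\times D_2 .
$$
Note that $|D_5|\geq\frac89|D_0|$. An integer $M=M(d)$ will be fixed at
the end of the proof. Given $M$, we take $\lambda>0$ small and set
$$
  \mu=\lambda^{d-1+\alpha},\qquad h=\mu^{1/(d-1)},\qquad\eta=\mu^2 .
$$
In this section $C$ denotes constants that depend only on $d$.

A \emph{layer} is a finite family of smooth embeddings $\iota_j$ of a
neighborhood of $D_0$ into $\R^{d-1}$, with Jacobian $\mu$, such that
the sets $\iota_j(D_0)$ are disjoint and lie in the interior of $D_2$.
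The indices $j$ are the \emph{children}. We call $\iota_j(D_2)$ the
\emph{shadow} of $j$, and $Y_j=\iota_j(D_5)$ its \emph{inner zone}.

\medskip

\emph{Fine blocks.} Let $p=2h(1+\gamma)$. A fine block is a sequence of
$d$ layers. The $i$-th one consists of the maps $\xi'\mapsto z+h\xi'$,
where $z$ runs over
$$
  p\big(\Z^{d-1}+\tfrac id(1,\dots,1)\big)\cap D_3 .
$$
Two properties will be used, at points of $D_4^{\gamma/2}$.
\begin{enumerate}[label=(F\arabic*)]
\item For each such point $y'$, the set $\{y'\}^{2d\gamma h}$ lies in
  the interior of an inner zone of one of the $d$ layers.
\item An inner zone of layer $i+1$ meets each of the $2^{d-1}$
  surrounding inner zones of layer $i$ in a box with sides at least
  $h/d$.
\end{enumerate}
For (F1), consider the cubes of side $p$ centered at the points $z$.
Each of the $d-1$ coordinates of $y'$ is at distance less than $p/(2d)$
from the walls of these cubes for at most one value of $i$. So, for
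some $i$, $y'$ is within $h(1+\gamma)(1-1/d)$ of a center, and
$(1+\gamma)(1-1/d)+2d\gamma<1-5\gamma$. For (F2), the sides are at least
$2h(1-5\gamma)-p(1-1/d)\geq h/d$.

\medskip

\emph{Coarse blocks.} Let $t_4=1-4\gamma$ and
$D^-=[-t_4+\eta,t_4-\eta]^{d-1}$. Choose an integer $m$ such that
$w=t_4/m$ satisfies
$\mu|D_0|<w(2t_4)^{d-2}<\frac{11}{10}\mu|D_0|$. Thus $w$ is comparable
to $\mu$. We consider three families of pairs of boxes $E\subset O$.
\begin{itemize}
\item For $0\leq i<m$, the pair
  \begin{align*}
    E_i&=D^-\cap\{(i+\tfrac14)w\leq y_2\leq(i+1)w-\eta\},\\
    O_i&=\operatorname{int}D_4\cap\{iw<y_2<(i+1)w\},
  \end{align*}
  and its image under $y_2\mapsto-y_2$.
\item For $|i|<m$, the pair $E_i'=D^-\cap\{|y_2-iw|\leq\frac38w\}$,
  $O_i'=\operatorname{int}D_4\cap\{|y_2-iw|<\frac w2\}$.
\item For $|i|<m$, the pair $E_i''\subset O_i''$ defined in the same
  way with $y_3$ in place of $y_2$.
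\end{itemize}
In every pair $\mu|D_0|<|O|$ and $|E|<\frac34|O|<\mu|D_5|$.
Lemma~\ref{lemm:moser} gives an embedding with image in $O$ whose inner
zone contains $E$. The three resulting layers, in this order, form a
coarse block. All its shadows lie in $D_4$.

\subsection{The field}

Let $\calB$ be a $\lambda^\alpha/2$-dense subset of the closed unit
ball of $\R^d$, with at most $C\lambda^{-d\alpha}$ elements. We list
blocks in three consecutive parts. The first and third parts contain
$M$ fine blocks for each $\beta\in\calB$, and the second contains $M$
coarse blocks for each $\beta$. The \emph{offset} $\beta_j$ of a child
is the vector $\beta$ attached to its block.

There are $n\leq CM\lambda^{-d\alpha}$ layers, each with at most
$C/\mu$ children. The number of children is therefore at most
$$
  CM\lambda^{-d}\,\lambda^{1-(d+1)\alpha}=o(\lambda^{-d}).
$$
This is where the hypothesis $\alpha<1/(d+1)$ is needed. For small
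$\lambda$ we can choose maps $S_j\xi=x_j+\lambda\xi$ such that the
cubes $Q_j=S_j(Q)$ are disjoint and lie in the interior of $K$. We also
have $(1+\eta)^{2n+2}\leq2$ and
$$
  \rho:=10nh\leq\gamma/100 .
$$

Choose disjoint closed intervals $J_1<\dots<J_n$ in
$(-\frac13,\frac13)$, and let $\tau_t$ be the increasing affine map
from $[-1,1]$ onto $J_t$. For a child $j$ of the $t$-th layer put
$\Sigma_j(\xi)=(\tau_t(\xi_1),\iota_j(\xi'))$.
Theorem~\ref{theo:disc} gives a diffeomorphism $H$ of $\R^d$, compactly
supported in the interior of $K$, with $H\circ S_j=\Sigma_j$ on $Q$.
The field
$$
  U_1=\det(DH)\,(DH)^{-1}e_1
$$
is divergence-free, by Piola's identity. It equals
$\mu\lambda^{1-d}e_1=\lambda^\alpha e_1$ on each $Q_j$, and
\begin{equation}\label{eq:piola}
  U_1\cdot\nabla(\vartheta\circ H)
  =\det(DH)\,(\partial_1\vartheta)\circ H .
\end{equation}
By \eqref{eq:cut} there is a smooth divergence-free field $B$,
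supported in $K$, equal to $\beta_j$ on each $Q_j$. Let $a>0$ be the
small number given by Lemma~\ref{lemm:tube} below. With
$W_0=U_1-e_1+aB$ we define
$$
  U=e_1+\sum_{k\geq0}\ \sum_{j_1,\dots,j_k}\lambda^{k\alpha}\,
  W_0\circ(S_{j_1}\circ\dots\circ S_{j_k})^{-1}.
$$
Terms with the same $k$ have disjoint supports, so $U\in C^\alpha$ by
\eqref{eq:series}. The field $U$ is divergence-free and equals $e_1$
outside $K$. Moreover
\begin{equation}\label{eq:selfsim}
  U=U_1+aB\ \text{ outside }\bigcup_jS_j(K),\qquad
  U\circ S_j=\lambda^\alpha U+a\beta_j\ \text{ on }Q .
\end{equation}

\subsection{Transport along tubes}

Let $\Theta$ satisfy \eqref{eq:steady}, and put
$$
  \calE=\int_Q\big(\kappa|\nabla\Theta|^2+|f|\big).
$$
The \emph{sections} are the intervals $I^-=[-1,-\frac12]$,
$I^+=[\frac12,1]$ and $I_t^\pm=\tau_t(I^\pm)$. They are pairwise
disjoint. We regard the $t$-th layer as lying between $I_t^-$ and
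$I_t^+$, since the sets $\Sigma_j(K)$ do.

For $0<A<\infty$ let $\Phi_A(s)=A^2s^2/(A^2+s^2)$, and let
$\Phi_\infty(s)=s^2$. Then $\sqrt{\Phi_A}$ is $1$-Lipschitz,
$|\Phi_A''|\leq2$, and
$\frac12\min(s^2,A^2)\leq\Phi_A(s)\leq\min(s^2,A^2)$. For a section $I$,
a set $E\subset D_0$ and $c\in[-1,1]$ we put
$$
  N_A(I,E,c)=\frac1{|I|}\int_{I\times E}\Phi_A(\Theta\circ H^{-1}-c),
  \qquad N=N_\infty .
$$
From now on $C'$ denotes constants that may depend on the whole
construction, but not on $g,\kappa,\Theta,f,E,c,A$, nor on the constant
$C_*$ introduced below. We write $X\lesssim Y$ for $X\leq CY+C'\calE$.

\begin{lemma}\label{lemm:tube}
  There are $a,\kappa_0>0$ such that the following holds if
  $\norm{g}\leq a$ and $\kappa\leq\kappa_0$. Let $I,I'$ be sections and
  let $E$ be closed, with $E^\eta\subset D_0$. Assume that each shadow
  of each layer between $I$ and $I'$ is contained in $E$ or disjoint
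  from $E^\eta$. Then
  $$
    N_A(I,E,c)\leq(1+\eta)N_A(I',E^\eta,c)+C'\calE .
  $$
\end{lemma}

\begin{proof}
  We may assume $I\neq I'$. Let $q=\Phi_A(\Theta-c)$, and let $\psi$ be
  Lipschitz and vanish on $\partial Q$. We test \eqref{eq:steady}
  against $\Phi_A'(\Theta-c)\psi$. Since
  $|\Phi_A'(\Theta-c)||\nabla\Theta|\leq q+|\nabla\Theta|^2$, we obtain
  \begin{equation}\label{eq:test}
    \Big|\int q\,(U+g)\cdot\nabla\psi\Big|
    \leq\kappa\int q|\nabla\psi|
    +C(\norm{\psi}+\norm{\nabla\psi})\,\calE .
  \end{equation}
  Let $\vartheta_0(y_1)$ be continuous, equal to $1$ between $I$ and
  $I'$, affine on each of them, and zero elsewhere. Let $\sigma$ be an
  affine map from $[-1,1]$ onto $[\eta/2,\eta]$ that decreases from $I'$
  towards $I$. Put
  $$
    \Pi(y)=\min\Big(1,\tfrac2\eta\big(\sigma(y_1)-\dist(y',E)\big)_+\Big),
    \qquad\vartheta=\vartheta_0\Pi .
  $$
  Then $\Pi=1$ above $E$, $\Pi=0$ above the complement of $E^\eta$, and
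  $|\nabla\Pi|\leq(1+4/\eta)|\partial_1\Pi|$ almost everywhere. By
  assumption, $\vartheta$ is constant on each $\Sigma_j(K)$.

  Take $\psi=\vartheta\circ H$ and $\tilde q=q\circ H^{-1}$. By
  \eqref{eq:piola}, \eqref{eq:selfsim} and \eqref{eq:test},
  $$
    \Big|\int\tilde q\,\partial_1\vartheta\Big|
    \leq\eps\int\tilde q\,|\nabla\vartheta|+C'\calE,
    \qquad\eps=C''(a+\kappa_0),
  $$
  where $C''$ depends only on $H$ and $B$. Put
  $X=|I|^{-1}\int_{I\times D_0}\tilde q\,\Pi$, define $X'$ likewise
  with $I'$, and let $Y=\int\tilde q\,\vartheta_0|\partial_1\Pi|$. The
  last inequality gives
  $$
    X-X'+Y\leq\eps\big(X+X'+(1+4/\eta)Y\big)+C'\calE .
  $$
  It suffices to choose $a$ and $\kappa_0$ such that $\eps\leq\eta/5$.
\end{proof}

Until the end of the next proof we keep the assumptions
$\norm{g}\le a$ and $\kappa\le\kappa_0$.

\begin{corollary}\label{coro:tube}
  \begin{enumerate}[label=(\roman*)]
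  \item Let $E\subset D_1^{\gamma/2}$ be closed. If no coarse layer lies
    between $I$ and $I'$, or if $E^\rho\cap D_4=\emptyset$, then
    $N_A(I,E,c)\lesssim N_A(I',E^\rho,c)$.
  \item If $R\subset D_0$ is a closed box with sides at least $4\eta$,
    and $c,c'\in[-1,1]$, then
    $|R||c-c'|^2\lesssim N(I_t^+,R,c)+N(I_{t+1}^-,R,c')$.
  \end{enumerate}
\end{corollary}

\begin{proof}
  For (i), we apply Lemma~\ref{lemm:tube} from each section to the next.
  Before crossing a fine layer, we add to the current set all the
  shadows that meet its $\eta$-neighborhood. These shadows have diameter
  at most $2h$, and distinct shadows of the layer are more than $\eta$
  apart. So the lemma applies, and the set grows by at most $3h$. At the
  other steps it grows by $\eta$. The total growth is less than $\rho$,
  and the total factor is at most $2$.

  For (ii), let $R'$ be the concentric box of half the size. The lemma
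  gives $N(I_{t+1}^-,R',c)\lesssim N(I_t^+,R,c)$, and we use the triangle
  inequality on $I_{t+1}^-\times R'$.
\end{proof}

\subsection{Induction on the diffusivity}

Say that a divergence-free field $g$ on $Q$ is \emph{admissible} if
$\norm{g}\leq a$ and $[g]_\alpha\leq\delta:=a\lambda^\alpha/(2\sqrt d)$.
Since $H$ is the identity on $I^\pm\times D_0$, Theorem~\ref{theo:cell}
follows from the first inequality below. The second one is needed to
close the induction.

\begin{proposition}\label{prop:ind}
  For suitable $C_0=C_0(d)$, $M$, $\lambda$ and $C_*$, the following
  holds. If $g$ is admissible, $\kappa>0$ and $\Theta$ satisfies
  \eqref{eq:steady}, there is $c_Q\in[-1,1]$ such that, for both signs,
  all closed $E\subset D_1$ and all $c\in[-1,1]$,
  \begin{align}
    N(I^\pm,D_5,c_Q)&\leq C_*\calE,\label{eq:A}\\
    N(I^\pm,E,c)&\leq C_0N(I^\mp,E^\gamma,c)+C_0|c-c_Q|^2+C_*\calE .
    \label{eq:B}
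  \end{align}
\end{proposition}

For $\kappa\geq\kappa_0$ this follows from the usual Poincar\'e
inequality, with $c_Q$ the mean of $\Theta$, provided $C_0\geq2^d$ and
$C_*\geq C/\kappa_0$. By induction, it is enough to prove the statement
for a given $\kappa<\kappa_0$, assuming it for the diffusivity
$\kappa\lambda^{-1-\alpha}$. We place ourselves in this situation.

By \eqref{eq:selfsim}, the function $\Theta\circ S_j$ satisfies
\eqref{eq:steady} with diffusivity $\kappa\lambda^{-1-\alpha}$, source
$\lambda^{1-\alpha}f\circ S_j$ and perturbation
$g_j=\lambda^{-\alpha}(g\circ S_j+a\beta_j)$. The corresponding value
of $\calE$ is
$$
  \calE_j=\mu^{-1}\int_{Q_j}\big(\kappa|\nabla\Theta|^2+|f|\big).
$$
Choose $\beta\in\calB$ with $|g(0)+a\beta|\leq a\lambda^\alpha/2$. For
every child with offset $\beta$, the field $g_j$ is admissible. So
\eqref{eq:A} and \eqref{eq:B} hold for $\Theta\circ S_j$, with some
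constant $c_j$. If $j$ belongs to the $t$-th layer, the quantity
$N(I^\pm,E,c)$ computed for $\Theta\circ S_j$ equals
$\mu^{-1}N(I_t^\pm,\iota_j(E),c)$. In particular
\begin{equation}\label{eq:child}
  N(I_t^\pm,Y_j,c_j)\leq V_j:=\mu C_*\calE_j .
\end{equation}
The cubes $Q_j$ are disjoint. Hence in each of the three parts we can
select a block with offset $\beta$ such that
\begin{equation}\label{eq:best}
  \sum_{j\text{ in the block}}V_j\leq V:=C_*\calE/M .
\end{equation}
We need three lemmas.

\begin{lemma}\label{lemm:coarse}
  Let $D^*=[-t_4+2\eta,t_4-2\eta]^{d-1}$. There exist $c_Q\in[-1,1]$
  and a section $I_*$ of a coarse layer such that
  $N(I_*,D^*,c_Q)\lesssim V$.
\end{lemma}

\begin{proof}
  Let $t,t+1,t+2$ be the layers of the selected coarse block. Write
  $c_i'$ and $c_k''$ for the constants of the children attached to
  $E_i'$ and $E_k''$. The boxes $E_i'\cap E_k''$ are disjoint and have
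  measure comparable to $w^2$. We apply Corollary~\ref{coro:tube}~(ii) to
  each of them and sum, using \eqref{eq:child} and \eqref{eq:best}:
  $$
    w^2\sum_{i,k}|c_i'-c_k''|^2\lesssim V .
  $$
  So one of the $c_k''$, which we call $c_Q$, satisfies
  $\mu\sum_i|c_i'-c_Q|^2\lesssim V$.

  Each box $E$ of the first family meets some $E_i'$ in a box of width
  $w/8$, and each $E_i'$ is used at most twice. The same corollary shows
  that $\mu\sum_j|c_j-c_Q|^2\lesssim V$, where $j$ now runs over the
  layers $t$ and $t+1$.

  Let $I_*=I_t^+$. By \eqref{eq:child}, the union of the boxes of the
  first family contributes $\lesssim V$ to $N(I_*,\cdot,c_Q)$. By
  Lemma~\ref{lemm:tube}, applied between $I_t^+$ and $I_{t+1}^-$, so
  does the union of the boxes $E_i'$ shrunk by $\eta$ on each side.
  These two unions cover $D^*$.
\end{proof}

\begin{lemma}\label{lemm:trunc}
  Let $I$ be a section of the third part, let $E\subset D_3$ be closed,
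  and let $0<A<\infty$. Then
  $$
    N_A(I,E,c)\lesssim N(I^-,E^{3\rho},c)+|c-c_Q|^2+V+\eta A^2 .
  $$
  The first term on the right can be omitted if $E^\rho\subset D_4$.
\end{lemma}

\begin{proof}
  Let $I'$ and $I''$ be the first and last sections of the second part.
  By Corollary~\ref{coro:tube}~(i),
  $$
    N_A(I,E,c)\lesssim N_A(I'',D_4^{2\eta},c)+N_A(I'',F,c),
    \qquad F=\overline{E^\rho\setminus D_4^{2\eta}} .
  $$
  All coarse shadows lie in $D_4$. So Lemmas~\ref{lemm:tube} and
  \ref{lemm:coarse} give
  $$
    N_A(I'',D_4^{2\eta},c)\lesssim N_A(I_*,D_4^{3\eta},c)
    \lesssim V+|c-c_Q|^2+\eta A^2,
  $$
  where we used $\Phi_A\leq A^2$ on $D_4^{3\eta}\setminus D^*$. The set
  $F^\eta$ misses $D_4$. Hence
  $$
    N_A(I'',F,c)\lesssim N_A(I',F^\eta,c)\lesssim N(I^-,E^{3\rho},c).
  $$
  Finally, $F$ is empty if $E^\rho\subset D_4$.
\end{proof}

Number the layers of the selected block of the third part as
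$t+1,\dots,t+d$. Let $\mathcal R$ be the family of closed cubes of side
$p$ that are concentric with the inner zones of layer $t+1$ and meet
$D_4^{3\rho}$. For $R\in\mathcal R$, let $j(R)$ be the corresponding
child and $c_R=c_{j(R)}$.

\begin{lemma}\label{lemm:fine}
  There is $C_1=C_1(d,C_0)$ such that
  $\sum_{R\in\mathcal R}N(I_{t+d}^+,R,c_R)\lesssim C_1V$.
\end{lemma}

\begin{proof}
  Let $\calJ(R)$ be the set of children of the block whose centers are
  within $3p$ of the center of $R$. By (F2), each $j\in\calJ(R)$ is
  joined to $j(R)$ by a chain of at most $C$ children, in which
  neighbors belong to consecutive layers and have inner zones that
  overlap in a box with sides at least $h/d$. For two such neighbors,
  Corollary~\ref{coro:tube}~(ii) gives
  $\mu|c_j-c_{j'}|^2\lesssim V_j+V_{j'}$. Each child occurs in at most
  $C$ chains. Therefore
  \begin{equation}\label{eq:WR}
    \sum_{R}W_R\lesssim V,\qquad\text{where }
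    W_R=\sum_{j\in\calJ(R)}\big(\mu|c_j-c_R|^2+V_j\big).
  \end{equation}

  Fix $R$ and put $F_d=R$. Given $F_i$, let $G_i$ be the set
  $F_i^{\gamma h}$ with the interiors of the inner zones of layer $t+i$
  removed, and let $F_{i-1}=G_i^\eta$. A point of $G_1$ would be within
  $2d\gamma h$ of every $G_i$. By (F1), $G_1$ is empty.

  We estimate $N(I_{t+i}^+,F_i,c_R)$. On each set $F_i\cap\iota_j(D_1)$
  we use \eqref{eq:B} for the child $j$. The rest of $F_i$ is at
  distance at least $\gamma h$ from the shadows of the layer, and there
  we use Lemma~\ref{lemm:tube}. With \eqref{eq:child}, this yields
  \begin{align*}
    N(I_{t+i}^+,F_i,c_R)
    &\lesssim C_0N(I_{t+i}^-,F_i^{\gamma h},c_R)+C_0W_R\\
    &\lesssim C_0N(I_{t+i}^-,G_i,c_R)+C_0W_R .
  \end{align*}
  For $i\geq2$, Lemma~\ref{lemm:tube} also gives
  $N(I_{t+i}^-,G_i,c_R)\lesssim N(I_{t+i-1}^+,F_{i-1},c_R)$. After $d$
  steps we get $N(I_{t+d}^+,R,c_R)\lesssim C_0^dW_R$, and we conclude by
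  \eqref{eq:WR}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ind}]
  We treat the upper sign. Let $E\subset D_1$ be closed, and put
  $F=E\cap D_4^{2\rho}$. Corollary~\ref{coro:tube}~(i), applied to
  $\overline{E\setminus F}$ and to $F$, gives
  \begin{equation}\label{eq:split}
    N(I^+,E,c)\lesssim N(I^-,E^\gamma,c)+N(I_{t+d}^+,F^\rho,c).
  \end{equation}
  Let $\mathcal R'$ consist of the cubes of $\mathcal R$ that meet
  $F^\rho$, and put $S=\mu\sum_{R\in\mathcal R'}|c_R-c|^2$. By
  Lemma~\ref{lemm:fine},
  \begin{equation}\label{eq:S}
    N(I_{t+d}^+,F^\rho,c)\lesssim S+C_1V .
  \end{equation}
  Assume $S>0$ and let $A=\max_{R\in\mathcal R'}|c_R-c|$. For
  $R\in\mathcal R'$ we have $|c_R-c|^2\leq2\Phi_A(c_R-c)$. By
  \eqref{eq:child},
  $$
    \mu|c_R-c|^2\leq CN_A(I_{t+1}^-,Y_{j(R)},c)+CV_{j(R)} .
  $$
  These inner zones are disjoint and lie in $F^{2\rho}$. We sum and apply
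  Lemma~\ref{lemm:trunc}:
  \begin{equation}\label{eq:absorb}
    S\lesssim N(I^-,E^\gamma,c)+|c-c_Q|^2+V+\eta A^2 .
  \end{equation}
  Since $\eta A^2\leq\mu S$, the last term is absorbed when $\lambda$ is
  small. Combining \eqref{eq:split}--\eqref{eq:absorb}, we obtain
  \begin{equation}\label{eq:final}
    N(I^+,E,c)\leq C_2N(I^-,E^\gamma,c)+C_2|c-c_Q|^2
    +\Big(\frac{C_3C_*}M+C'\Big)\calE .
  \end{equation}
  Here $C_2$ depends only on $d$, and $C_3$ only on $d$ and $C_0$. If
  $E=D_5$, then $F=E$ and $F^{3\rho}\subset D_4$. In that case the term
  $N(I^-,E^\gamma,c)$ is absent from \eqref{eq:split}, \eqref{eq:absorb}
  and \eqref{eq:final}.

  The lower sign is treated in the same way, with the same $c_Q$. One
  uses the selected block of the first part and reverses the order of
  the sections; Lemma~\ref{lemm:tube} and the induction hypothesis hold
  in both directions.

  It remains to fix the constants, in the following order:
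  $C_0=\max(C_2,2^d)$, then $M\geq2C_3$, then $\lambda$, then $a$ and
  $\kappa_0$, and finally $C_*\geq\max(2C',C/\kappa_0)$. Then
  \eqref{eq:final} gives \eqref{eq:B}, and with $E=D_5$, $c=c_Q$ it
  gives \eqref{eq:A}.
\end{proof}

\section{Proof of Theorem \ref{theo:straight}: straightening away from
  the zeros}\label{sec:straight}

We add the frequency bands of $u$ one after the other. A band whose
averages along trajectories are small can be produced, up to a small
error, by a change of variables. To make these averages small, we first
displace the trajectories at random. The notation is independent of
that of \S\ref{sec:cell}.

\subsection{Scales and random displacements}

Let $b=\alpha^2/5$. We choose $\eps>0$ small in terms of $d$ and
$\alpha$, and then $r_0>0$ small in terms of all the data. For $k\geq0$
put
\begin{gather*}
  r_{k+1}=r_k^{1+\eps},\qquad s_k=r_k^{1+\eps/2},\qquad
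  \ell_k=r_k^{1-\alpha+2b},\qquad L_k=r_k^{1-\alpha+b},\\
  \Omega_k=\{|u|>r_k^\eps\}.
\end{gather*}
Constants $C$ do not depend on $k$ or $r_0$. The notation
$O(r_k^{t-})$ stands for a quantity bounded by $Cr_k^{t-\nu\eps}$, where
$\nu$ depends only on $d$ and $\alpha$. The distance from $\Omega_k$ to
the complement of $\Omega_{k+1}$ is at least $r_k^{\eps/\alpha}/C$.

Let $u_k=\varphi(r_kD)u$, where the Fourier multiplier
$\varphi\in C_c^\infty(\R^d)$ is even and equals $1$ near the origin. Put
$z_k=u_{k+1}-u_k$. Then $z_k=\dv A_k$, where
$(A_k)_{ij}=\Delta^{-1}(\partial_jz_{k,i}-\partial_iz_{k,j})$. A dyadic
decomposition gives, for $m\geq1$,
\begin{gather*}
  \norm{u_k}_\alpha\leq C,\qquad\norm{u-u_k}\leq Cr_k^\alpha,\qquad
  \norm{D^mu_k}\leq C_mr_k^{\alpha-m},\\
  \norm{A_k}\leq Cr_k^{1+\alpha},\qquad\norm{DA_k}\leq Cr_k^\alpha,\qquad
  \norm{D^{m+1}A_k}\leq C_mr_{k+1}^{\alpha-m},\\
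  \norm{\Delta^{-m}z_k}\leq C_mr_k^{\alpha+2m}.
\end{gather*}
For $k\geq1$ let $\chi_k$ be smooth with values in $[0,1]$, equal to $1$
on $\Omega_k$, supported in $\Omega_{k+1}$, with
$\norm{D^m\chi_k}\leq C_mr_k^{-m\eps/\alpha}$. Let $\chi_0=0$. The field
$w_k=\dv(\chi_kA_k)=\chi_kz_k+A_k\nabla\chi_k$ is divergence-free, and
\begin{equation}\label{eq:w}
  \norm{w_k}\leq Cr_k^\alpha,\qquad
  \norm{D^mw_k}\leq Cr_{k+1}^{\alpha-m}\quad(m=1,2).
\end{equation}

Let $(x_{k,i})_i$ be the points of the grid of mesh
$1/\lceil1/\ell_k\rceil$ that lie in $\Omega_{k+4}$. Let the $Y_{k,i}$ be
independent random vectors with a common density in $C_c^\infty(\R^d)$.
Fix a cutoff $\zeta$ equal to $1$ near $[-1,1]^d$ and, with the notation
\eqref{eq:cut}, put
$$
  \xi_k(x)=s_k\sum_iY_{k,i}^\zeta\Big(\frac{x-x_{k,i}}{\ell_k}\Big).
$$
This divergence-free field is supported in $\Omega_{k+5}$. Its value at
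$x$ involves only the indices with $|x_{k,i}-x|\leq C\ell_k$. If
$x\in\Omega_{k+3}$, this value is the sum of some $s_kY_{k,i}$ and of a
vector independent of $Y_{k,i}$. The time-one flow $\Xi_k$ of $\xi_k$
satisfies, for $0\leq m\leq2$,
\begin{equation}\label{eq:Xi}
  \norm{D^m(\Xi_k-\mathrm{id})}\leq Cs_k\ell_k^{-m},\qquad
  \norm{\Xi_k^{-1}-\mathrm{id}+\xi_k}\leq Cs_k^2/\ell_k .
\end{equation}

\subsection{The iteration}

Let $v_0=u_0$. Given $v_k$, put $v_k'=\Xi_k^*v_k$. Let $W_k$ be the
mollification of $v_k'$ at scale $r_k$, and let $\phi_t$ be its flow.
Define
$$
  \eta_k=\int_0^{L_k}\Big(1-\frac t{L_k}\Big)\phi_t^*w_k\,dt,\qquad
  \overline w_k=\frac1{L_k}\int_0^{L_k}\phi_t^*w_k\,dt .
$$
By \eqref{eq:lie} and an integration by parts,
\begin{equation}\label{eq:homol}
  [\eta_k,W_k]=w_k-\overline w_k .
\end{equation}
Let $\Psi_k$ be the time-one flow of $\eta_k$. We set
$$
  v_{k+1}=\Psi_k^*v_k'+z_k-w_k,\qquad R_k=v_{k+1}-v_k-z_k .
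$$
All these fields are smooth and divergence-free. The field $v_{k+1}$
depends only on $\xi_0,\dots,\xi_k$, and $v_k=u_k+\sum_{j<k}R_j$.

For $k\geq1$, let $\calG_k$ be the event that every trajectory
$\Gamma:[0,L_k]\to\Omega_{k+2}$ of $v_{k-1}$ satisfies
\begin{equation}\label{eq:good}
  \Big|\frac1{L_k}\int_0^{L_k}
  z_k\big(\Gamma-\xi_{k-1}(\Gamma)-\xi_k(\Gamma)\big)\,dt\Big|
  \leq r_k^{\alpha+b/3}.
\end{equation}
It depends only on $\xi_0,\dots,\xi_k$.

\begin{lemma}\label{lemm:step}
  There is a constant $C_4$ such that, if $k\geq0$ and
  $\calG_1,\dots,\calG_k$ hold, then $R_k$ is supported in
  $\Omega_{k+5}$ and
  \begin{gather*}
    \norm{R_k}\leq r_k^{\alpha/2},\qquad
    \norm{R_k}_\alpha\leq r_k^{\eps(1-\alpha)/3},\\
    \norm{v_{k+1}-v_k'}\leq Cr_k^\alpha,\qquad
    \norm{Dv_{k+1}}\leq C_4r_{k+1}^{\alpha-1}.
  \end{gather*}
\end{lemma}

\begin{proof}
  We argue by induction, and drop the index $k$ when possible. We know
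  that $\norm{v-u_k}_\alpha\leq1$ and $\norm{Dv}\leq C_4r^{\alpha-1}$.
  The constants $C$ below do not depend on $C_4$.

  \smallskip

  \emph{The displacement.} Write
  $v'-v=((D\Xi)^{-1}-I)\,v\circ\Xi+(v\circ\Xi-v)$. By \eqref{eq:Xi} and
  \eqref{eq:interp},
  \begin{align*}
    \norm{v'-v}&\leq Cs/\ell+Cs^\alpha\leq Cr^{\alpha-2b},\\
    \norm{v'-v}_\alpha&\leq Cs\ell^{-1-\alpha}+Cs^{1-\alpha}\norm{Dv}
    \leq Cr^b+CC_4r^{\eps(1-\alpha)/2},\\
    \norm{Dv'}&\leq C\norm{Dv}+Cs\ell^{-2}\leq r_{k+1}^{\alpha-1}.
  \end{align*}
  In particular $\norm{v'}_\alpha\leq C$. So $\norm{W-v'}\leq Cr^\alpha$
  and $\norm{D^mW}\leq C_mr^{\alpha-m}$ for $m\geq1$. As
  $L\norm{DW}\leq Cr^b$, Gronwall's lemma gives
  $\norm{D^m(\phi_t-\mathrm{id})}\leq Cr^{b+1-m}$ for $1\leq m\leq3$ and
  $t\leq L$. Therefore $\phi_t^*w$ and $\overline w$ satisfy
  \eqref{eq:w}.

  \smallskip

  \emph{The average.} We claim that
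  \begin{equation}\label{eq:wbar}
    \norm{\overline w}\leq2r^{\alpha+b/3}.
  \end{equation}
  This is trivial for $k=0$. For $k\geq1$, the bounds on $D\phi_t$,
  $\chi_k$ and $A_k$ give
  $$
    \overline w(x)=\frac{\chi_k(x)}L\int_0^Lz_k(\phi_t(x))\,dt
    +O(r^{\alpha+b-}).
  $$
  By induction, $W$ differs from
  $\Xi_k^*v_{k-1}'=\Xi_k^*\Xi_{k-1}^*v_{k-1}$ by $O(r^{\alpha-})$. Up to
  time $L$, the trajectories of these two fields issued from $x$ thus
  differ by $O(r^{1+b-})$. Since $s^2/\ell\leq r^{1+b}$, \eqref{eq:Xi}
  shows that
  $$
    \phi_t(x)=\Gamma(t)-\xi_{k-1}(\Gamma(t))-\xi_k(\Gamma(t))
    +O(r^{1+b-})
  $$
  for a trajectory $\Gamma$ of $v_{k-1}$. If $\chi_k(x)\neq0$, this
  trajectory stays in $\Omega_{k+2}$. As
  $\norm{Dz_k}=O(r^{\alpha-1-})$, \eqref{eq:wbar} follows from
  \eqref{eq:good}.

  \smallskip

  \emph{The conjugation.} The field $\eta$ is supported in
  $\Omega_{k+2}$, and $\norm{D^m\eta}=O(r^{b+1-m-})$ for
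  $0\leq m\leq2$. Its flow $\psi_\tau$ then satisfies
  \begin{equation}\label{eq:Psi}
    \norm{D^m(\psi_\tau-\mathrm{id})}=O(r^{b+1-m-})
    \qquad(0\leq m\leq2,\ 0\leq\tau\leq1).
  \end{equation}
  Consequently, if $\norm{X}\leq Cr^\alpha$ and
  $\norm{DX}\leq Cr_{k+1}^{\alpha-1}$, then
  $$
    \norm{\psi_\tau^*X-X}=O(r^{\alpha+b-}),\qquad
    \norm{D(\psi_\tau^*X)}\leq Cr_{k+1}^{\alpha-1}.
  $$
  This applies to $v'-W$, $w$ and $\overline w$. By \eqref{eq:lie} and
  \eqref{eq:homol}, the field $R'=\Psi^*v'-v'-w$ is equal to
  $$
    \Psi^*(v'-W)-(v'-W)+\int_0^1(\psi_\tau^*w-w)\,d\tau
    -\int_0^1\psi_\tau^*\overline w\,d\tau .
  $$
  Hence $\norm{R'}\leq Cr^{\alpha+b/3}$ and
  $\norm{DR'}\leq Cr_{k+1}^{\alpha-1}$. By \eqref{eq:interp},
  $\norm{R'}_\alpha=O(r^{(1-\alpha)b/3-})$. Since $R_k=(v'-v)+R'$ and
  $v_{k+1}=v'+z_k+R'$, all the assertions follow.
\end{proof}

\subsection{Absence of resonances}

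\begin{lemma}\label{lemm:prob}
  With positive probability, all the events $\calG_k$ hold.
\end{lemma}

\begin{proof}
  Fix $k\geq1$ and write $r=r_k$, $L=L_k$. We condition on the variables
  $Y_{j,i}$ with $j\neq k-1$, and assume that
  $\calG_1,\dots,\calG_{k-2}$ hold. These events and the field $v_{k-1}$
  are determined by the conditioning. It suffices to show that $\calG_k$
  fails with conditional probability at most $r$, since $\sum r_k<1$.

  For $j\leq k-2$, Lemma~\ref{lemm:step} gives
  $|R_j|\leq r_j^{\alpha/2}r_{j+5}^{-\eps}|u|$ pointwise. Hence
  $|v_{k-1}|\geq|u|/2-Cr_{k-1}^\alpha\geq r_{k+2}^\eps/4$ on
  $\Omega_{k+2}$. Fix a trajectory $\Gamma$ as in \eqref{eq:good}. Its
  velocity varies by at most $CL^\alpha$, so
  \begin{equation}\label{eq:sweep}
    |\Gamma(t)-\Gamma(t')|\geq r_{k+2}^\eps|t-t'|/8 .
  \end{equation}

  Let $X_t$ be the integrand in \eqref{eq:good}. It is bounded by
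  $Cr^\alpha$. It has the form $z_k(y-s_{k-1}Y_{k-1,i})$, with $y$
  independent of $Y_{k-1,i}$. We write $z_k=\Delta^m\Delta^{-m}z_k$ and
  integrate by parts against the density of $Y_{k-1,i}$. For a large
  $m$ depending on $\eps$,
  $$
    |\mathbb{E}X_t|\leq C_mr^\alpha(r/s_{k-1})^{2m}
    =C_mr^\alpha r_{k-1}^{m\eps}\leq r^{\alpha+b}.
  $$

  Cut $[0,L]$ into $n=\lceil r^{-11b/12}\rceil$ equal intervals. As
  $\eps$ is small, $r_{k+2}^\eps L/n$ is much larger than $\ell_{k-1}$.
  By \eqref{eq:sweep}, the integrals of $X_t$ over the even intervals
  involve disjoint sets of variables and are independent. The same holds
  for the odd intervals. By Hoeffding's inequality, applied to each
  coordinate, the left side of \eqref{eq:good} exceeds
  $\frac12r^{\alpha+b/3}$ with probability at most
  $$
    C\exp(-nr^{2b/3}/C)\leq C\exp(-r^{-b/4}/C).
  $$

  Finally, take an $r^2$-dense subset of the set of starting points of
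  the trajectories in question, with at most $Cr^{-2d}$ elements. Since
  $L\norm{Dv_{k-1}}\leq1$, moving the starting point by $r^2$ changes
  the left side of \eqref{eq:good} by $O(r^{1+\alpha-})$. A union bound
  over this subset ends the proof.
\end{proof}

\subsection{Passing to the limit}

Fix an outcome for which all the $\calG_k$ hold. By
Lemma~\ref{lemm:step}, $v_k$ converges uniformly to
$v=u+\sum_kR_k\in X^\alpha$. This field vanishes on $Z$, and
$\norm{v-u}_\alpha\leq\delta$ if $r_0$ is small.

Put $G_k=\Xi_k\circ\Psi_k$. By \eqref{eq:Xi} and \eqref{eq:Psi},
$$
  \norm{G_k-\mathrm{id}}\leq r_k,\qquad\norm{DG_k-I}=O(r_k^{b-}),\qquad
  \norm{D^2G_k}=O(r_k^{b-1-}).
$$
Fix $j\geq1$ and let $T_k=G_j\circ\dots\circ G_k$ for $k\geq j$. These
maps preserve volume and are uniformly bi-Lipschitz, and
$\norm{D^2T_k}=O(r_k^{b-1-})$. Hence
$$
  \norm{DT_{k+1}-DT_k}\leq C\norm{D^2T_k}\,r_{k+1}+C\norm{DG_{k+1}-I}
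  =O(r_k^{b-}).
$$
So $T_k$ converges in $C^1$ to a volume-preserving $C^1$ diffeomorphism
$T$.

For $k\geq j$ we have $w_k=z_k$ on $\Omega_j$, that is,
$v_{k+1}=G_k^*v_k$ there. The total displacement $\sum_{k\geq j}r_k$ is
smaller than the distance from $\Omega_{j-1}$ to the complement of
$\Omega_j$. Therefore $v_{k+1}=T_k^*v_j$ on $\Omega_{j-1}$, and in the
limit $v=T^*v_j$ on $\Omega_{j-1}$. The open sets $\Omega_{j-1}$ cover
$\T^d\setminus Z$. This proves Theorem~\ref{theo:straight}, and with it
Theorem~\ref{theo:main}. \hfill\qed

\appendix

\section{Proof of Lemma \ref{lemm:moser}}\label{app:moser}

We use Moser's theorem \cite{Moser} in the following form. If two smooth
positive densities $J,J'$ on a connected open set differ by a compactly
supported function of integral zero, then $(J\circ G)\det DG=J'$ for
some compactly supported diffeomorphism $G$ of this set.

Let $D''$ be the closed cube centered at $0$ with $\mu|D''|=|E|$. It lies
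in the interior of $D'$. A product of increasing diffeomorphisms of
intervals gives a diffeomorphism $\iota_0:[-2,2]^n\to\overline O$ that
is affine near $D''$ and maps $D''$ onto $E$. Its Jacobian $J$ equals
$\mu$ near $D''$, and $\int J=|O|>\mu|D|$. So there is a smooth positive
$J'$ with the same integral, equal to $\mu$ near $D$ and to $J$ near the
boundary of $[-2,2]^n$. Apply Moser's theorem in
$(-2,2)^n\setminus D''$, which is connected because $n\geq2$, and extend
$G$ by the identity. Then $\iota=\iota_0\circ G$ has the required
properties. \hfill\qed

\section{Proof of Proposition \ref{prop:gdelta}}\label{app:gdelta}

By the energy identity,
$$
  2\Diss(u,\theta_0,\kappa)\leq\norm{\theta_0}_{L^2}^2
  -\int_1^2\norm{\theta_\kappa(t)}_{L^2}^2\,dt .
$$
Every weak-$*$ limit point of $\theta_\kappa$ as $\kappa\to0$ is a
bounded weak solution of the transport equation. If $u$ is conservative,
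lower semicontinuity shows that the right side tends to $0$.

Let $(\theta_0^m)$ be a sequence of bounded functions, dense in
$L^2(\T^d)$, and let $(\psi_m)$ be dense in
$L^1((0,\infty)\times\T^d)$. Let $A_{m,n}$ be the set of fields that
admit a weak solution with datum $0$, $|\theta|\leq1$ and
$\iint\theta\psi_m\geq1/n$. Let $B_{m,n}$ be the set of fields that admit
a weak solution with datum $\theta_0^m$,
$|\theta|\leq\norm{\theta_0^m}$ and
$$
  \int_0^n\norm{\theta(t)}_{L^2}^2\,dt
  \leq n\norm{\theta_0^m}_{L^2}^2-1/n .
$$
These sets are closed, by weak-$*$ compactness, and contain no
conservative field.

Conversely, suppose that $u$ belongs to none of them. Since $u$ avoids
the $A_{m,n}$, bounded solutions are unique. They are therefore the
limits of the $\theta_\kappa$. In particular they depend linearly on the
datum, and satisfy $|\theta|\leq\norm{\theta_0}$ and
$\norm{\theta(t)}_{L^2}\leq\norm{\theta_0}_{L^2}$ for almost every $t$.
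Since $u$ avoids the $B_{m,n}$, the last inequality is an equality for
each $\theta_0^m$, and by density for every bounded datum. So $u$ is
conservative. \hfill\qed

\end{document}
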